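\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\bbP}{\mathbb P}
\newcommand{\bbE}{\mathbb E}
\newcommand{\bbZ}{\mathbb Z}
\newcommand{\bbQ}{\mathbb Q}
\newcommand{\bbC}{\mathbb C}
\newcommand{\bG}{\mathbf G}
\newcommand{\cC}{\mathcal C}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\gep}{\varepsilon}
\newcommand{\tm}{t^q_{\mathrm{mix}}}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}

\title{Congruence quotients with cutoff}
\author{Claude}
\date{Autonomous unpublished manuscript}

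\begin{document}

\begin{abstract}
Consider a lazy symmetric random walk on a finitely generated subgroup of $\SL_2$ over a number field which is not virtually solvable. We show that its reduction modulo $q$ displays cutoff at the entropic time for almost all integers $q$. The result extends to Zariski-dense subgroups of products of copies of $\SL_2$, where the mixing time is a maximum over sets of factors. This proves Peres' conjecture on transitive expanders for almost all congruence quotients of these groups.
\end{abstract}

\maketitle

\section{Introduction}

Let $\mu$ be a finitely supported symmetric probability measure on $\GL_d(\bbZ[1/q_0])$ with $\mu(1)>0$, and let $\Gamma$ be the group generated by its support. We write $X_t$ for the product of $t$ independent samples of $\mu$. For $q$ prime to $q_0$, the reduction $X_t \bmod q$ is a reversible Markov chain on the finite group $\Gamma_q:=\Gamma \bmod q$. Its equilibrium is the uniform measure $\pi_q$, and we set
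\begin{equation}
\begin{split}
d_q(t)&:=\|\bbP(X_t \bmod q\in\cdot\,)-\pi_q\|_{TV},\\
\tm(a)&:=\min\{t \ |\ d_q(t)<a\}.
\end{split}
\end{equation}
These chains display \textsl{cutoff} along a set of moduli if $\tm(\gep)/\tm(1-\gep)$ tends to $1$ along that set for every $\gep\in(0,1/2)$.

\medskip

Peres suggested that a natural sequence of reversible chains has cutoff whenever the product of the mixing time and the spectral gap diverges (see \cite[Chapter 18]{LPW}). Some structure is needed for this to be true: Lacoin \cite{Lac} showed that it can fail even for $n$ independent copies of one chain. The best known open case is that of vertex-transitive expanders of bounded degree, which Peres conjectured always to have cutoff.

The graphs $\Gamma_q$ are the classical examples of such expanders. Their spectral gap goes back to Selberg's theorem for $\SL_2(\bbZ)$. It was extended to thin groups by Bourgain and Gamburd \cite{BG} and to all groups with perfect Zariski closure in \cite{SGV,SG}. A gap gives $\tm(a)\asymp \log q$, but it says nothing about cutoff.

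\medskip

Lubetzky and Peres \cite{LP} proved cutoff for Ramanujan graphs, and Ozawa \cite{Oz} gave an entropic proof. Later results assume an optimal property of a similar kind: the Sarnak--Xue density bound \cite{GK,NS}, a spectral comparison with the covering group together with rapid decay \cite{BL}, or long-range expansion \cite{Al}. No such property is known for a general measure $\mu$, even on $\SL_2(\bbZ)$. In the solvable setting, averaging over parameters gave cutoff for the Chung--Diaconis--Graham chain \cite{EV} and, under a Riemann hypothesis, for the $ax+b$ chain \cite{BV}.

\medskip

We prove that $X_t \bmod q$ has cutoff for almost all integers $q$, and we compute the mixing time, for every $\mu$ whose Zariski closure is built from copies of $\SL_2$. For squarefree $q$ this chain is $(X_t \bmod p)_{p\mid q}$, a product chain whose coordinates all use the same increments. We do not settle Peres' conjecture in general: a set of moduli of density zero is left out, and so are simple factors of higher rank.

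\section{Cutoff for almost all moduli}

Let $\fg$ be the Lie algebra of the Zariski closure of $\Gamma$. Our assumption is
\begin{equation}\label{A}\tag{A}
\fg\otimes\bbC=\fg_1\oplus\dots\oplus\fg_k,\quad \text{each ideal $\fg_i\simeq\mathfrak{sl}_2(\bbC)$ being preserved by $\Ad\Gamma$},
\end{equation}
with $k\ge1$. Set $D:=3k$. Let $\rho_i:\Gamma\to \mathrm{Aut}(\fg_i)\simeq\PGL_2(\bbC)$ be the adjoint action on $\fg_i$, and $\rho_I:=(\rho_i)_{i\in I}$ for $I\subset\{1,\dots,k\}$. With $H$ denoting Shannon entropy, we define
\begin{equation}
h_I:=\lim_{t\to\infty}\frac{H(\rho_I(X_t))}{t},\qquad
\tau:=\max_{I\neq\emptyset}\frac{3|I|}{h_I}.
\end{equation}
For $I\ne\emptyset$ the group $\rho_I(\Gamma)$ is non-amenable by the Tits alternative, so that $h_I>0$.

\begin{theorem}\label{main}
Assume \eqref{A}. There is a set $\cQ$, of density one among the integers prime to $q_0$ and also among the primes, such that for every $a\in(0,1)$
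\begin{equation}
\lim_{q\to\infty,\ q\in\cQ}\frac{\tm(a)}{\log q}=\tau .
\end{equation}
In particular there is cutoff along $\cQ$. Moreover $\log|\Gamma_q|\sim D\log q$ along $\cQ$.
\end{theorem}

For a number field $K$, we view $\SL_2(K)$ as a subgroup of $\GL_{2[K:\bbQ]}(\bbQ)$.

\begin{corollary}\label{coro}
Suppose that $\Gamma\subset\SL_2(K)$ is not virtually solvable, and set $h:=\lim H(X_t)/t$. Then for almost all $q$ there is cutoff at the entropic time $h^{-1}\log|\Gamma_q|$.
\end{corollary}

\begin{remark}
Take the lazy simple random walk generated by
$\left(\begin{smallmatrix}1&3\\0&1\end{smallmatrix}\right)$ and $\left(\begin{smallmatrix}1&0\\3&1\end{smallmatrix}\right)$, which is Lubotzky's standard example of a thin group. The group is free and $h=\frac14\log 3$, so cutoff occurs at time $12\log_3 q$. The theorem also applies to the Lubotzky--Phillips--Sarnak graphs with arbitrary weights, and to the orientation-preserving Apollonian group.

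The maximum in $\tau$ is needed. For two independent walks on $\SL_2(\bbZ)$ with entropies $h_1\neq h_2$, one has $\tau=3/\min(h_1,h_2)$, which exceeds the entropic value $6/(h_1+h_2)$.
\end{remark}

\begin{remark}
Suppose that $\Gamma\subset \SL_2(\bbZ)$ is free of rank $n\ge2$. The entropy of the lazy simple random walk is its speed times $\log(2n-1)$. Hence, for almost all $q$, all but a vanishing fraction of $\Gamma_q$ lies at distance $(1+o(1))\log_{2n-1}|\Gamma_q|$ from the identity. This is the least value permitted by the degree.
\end{remark}

The proof has two steps. We first show, in characteristic zero, that the walk leaves every hypersurface of degree $r$ in time $(\tau+o(1))\log r$. This is a sharp form of the escape from subvarieties of \cite{EMO}, and the intersection of translates which we use comes from the zero estimates of transcendence theory \cite{Ph}. We then show that points which lie on no hypersurface of degree $p^{1-\gep}$ occupy nearly $p^{D}$ residue classes for most primes $p$. This step is the determinant method of Bombieri--Pila and Heath-Brown \cite{BP,HB}, used in the spirit of Walsh's inverse sieve \cite{Wa}. Both steps are carried out conditionally on an arbitrary finite quotient which has already mixed, so the prime factors of $q$ can be added one at a time.

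\subsection{Notation and classical results}

We fix a rational basis of $\fg$ and set $Z_t:=\Ad(X_t)$, a $D\times D$ rational matrix. By \eqref{A}, the Zariski closure of $\Ad\Gamma$ is
$$\bG:=\prod_{i=1}^k\mathrm{Aut}(\fg_i).$$
It is a closed irreducible subvariety of dimension $D$ of the space of $D\times D$ matrices, and degrees are measured in that space. We set $\theta:=1/\tau$. We fix a number field $L$ and identifications such that every $\rho_i(g)$ is represented by a matrix of $\SL_2(L)$, defined up to sign. The letter $C$ stands for constants depending only on $\mu$.

We use three known results.
\begin{itemize}
\item[(K1)] (Shannon's theorem for random walks, \cite{KV}.) If $\nu_t$ is the law of $\rho_I(X_t)$, then $-t^{-1}\log\nu_t(\rho_I(X_t))\to h_I$ in probability.
\item[(K2)] (Law of large numbers, \cite[Theorem 4.28]{BQ}.) Let $M_t$ be a product of IID invertible matrices over a local field, with finitely supported law and top Lyapunov exponent $\lambda$. Then $t^{-1}\log\|M_t\|\to\lambda$ in probability. If the support acts irreducibly, then $t^{-1}\log\|wM_t\|\to\lambda$ in probability, uniformly over unit vectors $w$.
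\item[(K3)] (Expansion, \cite[Theorem 1]{SG}.) Suppose that the identity component of the Zariski closure of $\Gamma$ is perfect, as is the case under \eqref{A}. For each $M$ there is $\gamma>0$ such that the walk on $\Gamma_q$ has absolute spectral gap at least $\gamma$ whenever $q$ divides the $M$-th power of a squarefree integer prime to $q_0$.
\end{itemize}

\subsection{Proof of Corollary \ref{coro}}

Over $\bbC$, the group $\Gamma$ sits in a product of copies of $\SL_2(\bbC)$, one for each embedding of $K$, and each projection is Zariski-dense. The radical of $\fg$ has trivial projections, so $\fg$ is semisimple. Each simple ideal of $\fg\otimes\bbC$ is mapped isomorphically by some projection, and it is the unique ideal complementary to the kernel of that projection. This gives \eqref{A}. It also shows that each $\rho_i$ has kernel contained in $\{\pm1\}$. Hence $h_I=h$ for all $I\neq\emptyset$, and $\tau=D/h$. \qed

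\section{Escape from hypersurfaces}

We call a polynomial \textsl{admissible} if it does not vanish identically on $\bG$. Let $\phi:\Gamma\to Q$ be a surjective homomorphism onto a finite group, and set $Y_t:=\phi(X_t)$.

\begin{proposition}\label{escape}
For all $\gep,\delta>0$ there are $\eta>0$ and $T_0$, not depending on $\phi$, such that the following holds for integers $T\ge T_0$. Suppose that
\begin{equation}\label{mixed}
s\le T^{3/2}\quad\text{ and }\quad \log|Q|-H(Y_s)\le \eta T .
\end{equation}
Then for every family $(F_y)_{y\in Q}$ of admissible polynomials of degree at most $e^{(\theta-\gep)T}$,
\begin{equation}
\bbP\left(F_{Y_{s+T}}(Z_{s+T})=0\right)\le\delta .
\end{equation}
\end{proposition}

\begin{remark}
The constant $\theta$ is optimal. The variety $\rho_I(\bG)$ has dimension $3|I|$, so the $e^{(h_I+o(1))T}$ typical values of $\rho_I(X_T)$ lie on a hypersurface of degree $e^{(h_I/(3|I|)+o(1))T}$.
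\end{remark}

We remove the increments of the walk from the right, block by block, and follow the variety on which the shortened walk lies. Either its dimension drops, or many translates of its components coincide. The next lemma says that in the second case the number of components shrinks at the correct rate.

\subsection{Expansion on coset spaces}

\begin{lemma}\label{expand}
For all $\gep\in(0,\theta)$ and $\delta>0$ there is $j_0$ with the following property. Let $\Lambda$ be a subgroup of $\Gamma$, and suppose that the Zariski closure of $\Ad\Lambda$ has codimension at least $c\ge1$ in $\bG$. Then for $j\ge j_0$ and every finite $\cC\subset\Lambda\backslash\Gamma$,
\begin{equation}\label{expa}
\#\{\omega\in\Lambda\backslash\Gamma \ |\ \bbP(\omega X_j\in\cC)\ge\delta\}\le e^{-(\theta-\gep)cj}\,|\cC| .
\end{equation}
\end{lemma}

\begin{proof}
If we replace $\Lambda$ by a subgroup of finite index and $\cC$ by its preimage, both sides are multiplied by the index. So we may assume that the closure $\mathbf H$ of $\Ad\Lambda$ is connected. Let $\fh$ be its Lie algebra, and set $I:=\{i \ |\ \fg_i\not\subset\fh\}$. Then $c\le3|I|$, whence
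\begin{equation}\label{hI}
h_I\ge\theta c .
\end{equation}
We show that the coset $\omega X_j$ almost determines $\rho_I(X_j)$. The mechanism is the one behind the identification of Poisson boundaries with flag varieties (see \cite{BS} for rational matrices).

\medskip

For each $i\in I$ we attach a matrix to every coset. There are two cases.

Suppose first that $\mathbf H$ does not project onto the $i$-th factor. Its projection is then connected and solvable, so $\rho_i(\Lambda)$ preserves the line spanned by a row vector $A_i\ne0$. We may take $A_i$ with entries in an extension of $L$ of degree at most two. In this case we let $\sigma_i$ be the trivial one-dimensional representation.

Suppose now that the projection is onto. Exactly one simple ideal of a Levi factor of $\fh$ maps onto $\fg_i$. Since $\fg_i\not\subset\fh$, this ideal also maps onto some $\fg_{i'}$ with $i'\ne i$. The projections of $\fh$ to $\fg_i$ and to $\fg_{i'}$ then have the same kernel. All automorphisms of $\mathfrak{sl}_2$ are inner, so $\rho_{i'}=A_i\rho_iA_i^{-1}$ on $\Lambda$ for some $A_i\in \PGL_2(\bbC)$. This element is unique, hence represented by a matrix over $L$. In this case we set $\sigma_i:=\rho_{i'}$.

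In both cases $A_i(\Lambda g):=\sigma_i(g)^{-1}A_i\,\rho_i(g)$ is well defined up to a scalar, and
\begin{equation}\label{equiv}
A_i(\omega g)=\sigma_i(g)^{-1}A_i(\omega)\,\rho_i(g).
\end{equation}

Let $S$ be a finite set of places of $L$, containing the archimedean ones, outside of which all the matrices $\rho_i(g)$ are integral. For $v\in S$, we embed our matrices in a local field containing all quadratic extensions of $L_v$; there are only finitely many of these. Let $\|\cdot\|_v$ denote the largest absolute value of an entry, and let $\lambda_{i,v}$ be the top Lyapunov exponent of $\rho_i(X_j)$ at $v$.

Fix a small $\eta>0$. We call $(\omega,g)$ \textsl{regular} if for all $i\in I$ and $v\in S$,
\begin{gather}
\bbP(\rho_I(X_j)=\rho_I(g))\le e^{-(h_I-\eta)j},\label{R1}\\
e^{(\lambda_{i,v}-\eta)j}\le\|\rho_i(g)\|_v\le e^{(\lambda_{i,v}+\eta)j},\label{R2}\\
\|\sigma_i(g)^{-1}A_i(\omega)\rho_i(g)\|_v\ge e^{-\eta j}\|\sigma_i(g)\|_v\|A_i(\omega)\|_v\|\rho_i(g)\|_v .\label{R3}
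\end{gather}
By Zariski density, the action $A\mapsto\sigma_i(g)^{-1}A\rho_i(g)$ is irreducible, and only finitely many such actions occur. So (K1) and (K2) give a $j_0$, independent of $\Lambda$ and $\omega$, such that $(\omega,X_j)$ is regular with probability at least $1-\delta/2$ for $j\ge j_0$.

\medskip

Fix a coset $\omega'$. We claim that $\rho_I(g)$ takes at most $e^{C\eta j}$ values as $g$ ranges over the elements for which $(\omega'g^{-1},g)$ is regular.

Fix $i\in I$ and $v\in S$, and write $\lambda:=\lambda_{i,v}$. Take a row of $A_i(\omega')$ containing an entry of largest absolute value, and divide it by that entry. We obtain a vector $w$ which does not depend on $g$. Complete it to a matrix $N$ with first row $w$, determinant one and $\|N\|_v=1$. By \eqref{equiv} and \eqref{R3},
$$\|w\rho_i(g)^{-1}\|_v\le 2e^{\eta j}\|\rho_i(g)\|_v^{-1}.$$
Together with \eqref{R2}, this shows that the two rows of $N_g:=N\rho_i(g)^{-1}$ have norms at most $2e^{(2\eta-\lambda)j}$ and $2e^{(\eta+\lambda)j}$ respectively.

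If $g'$ is another such element, then $\rho_i(g'g^{-1})=N_{g'}^{-1}N_g$. As $\det N_{g'}=1$, each entry of this matrix is a sum of two terms, each of which is the product of an entry of a first row and an entry of a second row. Hence
$$\|\rho_i(g'g^{-1})\|_v\le 8e^{3\eta j}\qquad\text{for all } v\in S .$$
The entries are $S$-integers of $L$, and for large $j$ at most $e^{C\eta j}$ matrices satisfy these bounds. This proves the claim.

\medskip

Let $n$ be the left-hand side of \eqref{expa}. We sum $\bbP(X_j=g)$ over the regular pairs $(\omega,g)$ with $\omega g\in\cC$, grouping them first by $\omega$ and then by $\omega g$. The claim and \eqref{R1} give
$$n\delta/2\le|\cC|\,e^{C\eta j}e^{-(h_I-\eta)j}.$$
For small $\eta$ and large $j$, the lemma follows from \eqref{hI}.
\end{proof}

\subsection{Removing one block of increments}

We work in $\bG\times Q$, a disjoint union of copies of $\bG$ which we call fibres. The group $\Gamma$ acts on it by $(z,y)g:=(z\Ad g,\,y\phi(g))$, and this action preserves degrees. We identify $X_t$ with the point $(Z_t,Y_t)$.

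For $r\ge1$, an \textsl{$r$-set} is a subset of $\bG\times Q$ which in each fibre is the common zero set of polynomials of degree at most $r$, and which contains no whole fibre. We need two standard facts.

\begin{itemize}
\item[(B1)] The components of codimension $c$ of an $r$-set have total degree at most $\deg(\bG)\,|Q|\,r^c$.
\item[(B2)] Let $r>0$. Suppose that finitely many proper irreducible subvarieties $W$ of $\bG$ satisfy
$$\sum_W\deg(W)\,r^{-\codim W}\le (2^DD!)^{-1}.$$
Then some admissible polynomial of degree at most $r$ vanishes on all of them.
\end{itemize}

For (B1), cut $\bG$ by the defining equations one at a time. By B\'ezout's theorem the sum of $\deg(W)r^{\dim W}$ over the components never increases.

For (B2) with $r<1$, the family must be empty and the constant $1$ works. For $r\ge1$, the polynomials of degree at most $r$ restrict to a space of dimension larger than $r^D/D!$ on $\bG$. On $W$ they restrict to a space of dimension at most $\deg(W)(2r)^{\dim W}$ (see \cite{Ch}). So a dimension count gives the result.

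\medskip

Given an $r$-set $V$, let $V^{<c}$ be the union of its components of codimension less than $c$. Given also $j$ and $\delta$, we call an irreducible subvariety $W$ of $\bG\times Q$ \textsl{popular} if
$$\bbP(WX_j\text{ is a component of }V)\ge\delta/10 .$$
The stabilizer of $W$ has Zariski closure of dimension at most $\dim W$, since a coset of that closure is contained in $W$. We apply Lemma \ref{expand} to each $\Gamma$-orbit of subvarieties and use (B1). For $a\in(0,\theta)$, $c\geq 1$ and $j\ge j_0(a,\delta)$ this gives
\begin{equation}\label{popular}
\sum_{W\text{ popular},\ \codim W=c}\deg W\le\deg(\bG)\,|Q|\left(re^{-(\theta-a)j}\right)^c .
\end{equation}

\begin{lemma}\label{step}
Fix $\delta>0$, let $T$ be large and set $K:=T^3$. Suppose that $|Q|$, $r$ and the size of the support of $X_u$ are all at most $e^{T^2}$. Let $V$ be an $r$-set with $\bbP(X_{u+j}\in V)\ge\delta$, let $\Pi$ be the union of the popular subvarieties, and let $c\ge1$. Then there is a $Kr$-set $U$ such that $\bbP(X_u\in U)\ge\delta/2$ and
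\begin{equation}\label{drop}
\bbP(X_u\in U^{<c+1})\le\bbP(X_u\in\Pi)+\frac{10}{\delta}\,\bbP(X_{u+j}\in V^{<c}).
\end{equation}
\end{lemma}

\begin{proof}
Let $b_1,\dots,b_K$ be independent copies of $X_j$. With positive probability the following three statements hold, the first two for all $x$ in the support of $X_u$.
\begin{itemize}
\item[(i)] If $\bbP(xX_j\in V)\ge\delta/2$, then $xb_l\in V$ for at least $\delta K/4$ indices $l$.
\item[(ii)] If $\bbP(xX_j\in V^{<c})<\delta/10$, then $xb_l\in V^{<c}$ for fewer than $\delta K/8$ indices $l$.
\item[(iii)] If $W$ is not popular, then $Wb_l$ is a component of $V$ for fewer than $\delta K/8$ indices $l$.
\end{itemize}
Indeed, by Hoeffding's inequality each single condition fails with probability at most $e^{-\delta^2T^3/C}$, and there are at most $e^{CT^2}$ conditions. For (iii) it is enough to consider $W=W'b_l^{-1}$ with $W'$ a component of $V$, and to condition on $b_l$.

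Fix such a sample. Let $U$ be the set of points which belong to at least $\delta K/4$ of the translates $Vb_l^{-1}$. A point is in $U$ if and only if it lies in the union of any $K-\lceil\delta K/4\rceil+1$ of the translates. Each such union is defined by products of at most $K$ equations, so $U$ is a $Kr$-set. The hypothesis of (i) holds at $x=X_u$ with probability at least $\delta/2$, which gives $\bbP(X_u\in U)\ge\delta/2$.

Now let $W$ be a component of $U$ of codimension at most $c$. Being irreducible, $W$ is contained in at least $\delta K/4$ of the translates. For each of the corresponding $l$, either $Wb_l$ is a component of $V$, or it is strictly contained in one and hence lies in $V^{<c}$. If $W$ is not popular, then by (iii) the second case occurs at least $\delta K/8$ times. By (ii), every $x\in W$ in the support of $X_u$ then satisfies $\bbP(xX_j\in V^{<c})\ge\delta/10$. Markov's inequality gives \eqref{drop}.
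\end{proof}

\subsection{Proof of Proposition \ref{escape}}

Fix a small $a\in(0,1/4)$, depending on $\gep$, and set
$$j_c:=\lfloor a^{D+1-c}T\rfloor,\qquad c=1,\dots,D .$$
For large $T$ we have $j_1+\dots+j_c\le(1+2a)j_c\le2aT$. By \eqref{mixed} with $\eta\le 1$, the size conditions of Lemma \ref{step} hold throughout the argument below.

Let $\mathcal S(u,r,\beta)$ be the following statement: there are admissible polynomials $(F_y)$ of degree at most $r$ with $\bbP(F_{Y_u}(Z_u)=0)\ge\beta$. It is false when $r<1$ and $\beta>0$.

We claim that for each $\beta>0$ there is $\beta'>0$, depending only on $\beta$ and $D$, such that the following holds for small $\eta$ and large $T$. If $s+2aT\le u\le s+T$ and $1\le r\le e^{\theta T}$, then
\begin{equation}\label{round}
\mathcal S(u,r,\beta)\ \Longrightarrow\ \mathcal S\left(u-\ell,\ r\exp\left(-\frac{\theta-3a}{1+2a}\,\ell\right),\ \beta'\right)
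\quad\text{for some }\ell\in[j_1,2aT].
\end{equation}

\medskip

Let $V_0$ be the $r$-set defined by the $F_y$, and set $u_c:=u-j_1-\dots-j_c$. For $c=1,\dots,D$ in turn, we apply Lemma \ref{step} to $V_{c-1}$, with block length $j_c$ and with $\beta2^{1-c}$ in place of $\delta$. This produces $K^cr$-sets $V_c$ with $\bbP(X_{u_c}\in V_c)\ge\beta2^{-c}$. Let $\Pi_c$ be the popular set at step $c$. The numbers $\alpha_c:=\bbP(X_{u_c}\in V_c^{<c+1})$ satisfy
$$\alpha_0=0,\qquad \alpha_c\le\bbP(X_{u_c}\in\Pi_c)+\frac{10\cdot2^{c}}{\beta}\,\alpha_{c-1},\qquad\alpha_D\ge\beta2^{-D}.$$
The last inequality holds because $V_D^{<D+1}=V_D$. Hence there is a step $c$ with $\bbP(X_{u_c}\in\Pi_c)\ge2\beta'$, where $\beta'>0$ depends only on $\beta$ and $D$.

Set $r':=K^Dr\,e^{-(\theta-2a)j_c}$. By \eqref{popular}, the popular subvarieties at step $c$ satisfy
$$\sum_W\deg(W)\,(r')^{-\codim W}\le D\deg(\bG)\,|Q|\,e^{-aj_c}.$$
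So (B2) applies, with degree $r'$, in all fibres outside a set $E\subset Q$ with $|E|\le Ce^{-aj_1}|Q|$.

Since $u_c\ge s$ and $H(Y_t)$ is non-decreasing in $t$, the bound \eqref{mixed} gives
$$\bbP(Y_{u_c}\in E)\le\frac{\log|Q|-H(Y_{u_c})+\log2}{\log(|Q|/|E|)}\le\frac{\eta T+1}{aj_1-\log C}.$$
This is at most $\beta'$ when $\eta$ is small and $T$ is large. Taking the constant polynomial $1$ in the fibres of $E$, we obtain $\mathcal S(u_c,r',\beta')$. Finally $K^D\le e^{aj_1}$ for large $T$, so \eqref{round} holds with $\ell:=j_1+\dots+j_c$.

\medskip

Suppose now that the conclusion of the proposition fails, so that $\mathcal S(s+T,e^{(\theta-\gep)T},\delta)$ holds. We apply \eqref{round} repeatedly, until the time falls below $s+2aT$ or the degree falls below $1$. This takes at most $2a^{-D}$ rounds. The probabilities therefore stay bounded below in terms of $a$ and $\delta$ only, and one value of $\eta$ serves for all rounds.

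If the time falls below $s+2aT$, then the logarithm of the degree is at most
$$(\theta-\gep)T-\frac{\theta-3a}{1+2a}(1-2a)T,$$
which is negative for small $a$. In either case we reach a statement $\mathcal S$ with degree less than $1$ and positive probability, a contradiction. \qed

\section{Adding one prime}

We keep the notation $Y_t=\phi(X_t)$.

\begin{proposition}\label{sieve}
For every $\gep\in(0,1)$ there are $\eta=\eta(\gep)>0$ and $B_0$, not depending on $\phi$, such that the following holds for $B\ge B_0$. Suppose that
$$s\le(\log B)^{4/3}\quad\text{ and }\quad\log|Q|-H(Y_s)\le\eta\log B,$$
and set $t:=s+\lceil(\tau+\gep)\log B\rceil$. Then all but at most $B^{1-\eta}$ primes $p\le B$ satisfy
\begin{equation}
H(Z_t \bmod p \ |\ Y_t)\ge(D-\gep)\log B .
\end{equation}
\end{proposition}

\begin{proof}
Set $\kappa:=\gep/(6D)$, $r:=B^{1-\kappa}$ and $n:=\lfloor r^D/D!\rfloor$. We apply Proposition \ref{escape} with $T=t-s$. If $\eta$ is small and $B$ is large, then for all admissible $(F_y)$ of degree at most $r$,
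\begin{equation}\label{esc}
\bbP(F_{Y_t}(Z_t)=0)\le\kappa .
\end{equation}

Let $Z^1,\dots,Z^n$ be conditionally independent copies of $Z_t$ given $Y_t$. Choose an integer $b$ such that $b\Ad g$ is integral for every $g$ in the support of $\mu$. Let $w_l$ be the vector of all monomials of degree at most $r$ in the entries of $b^tZ^l$. Its coordinates are integers bounded by $e^{Ctr}$. Let $R$ be the rank of $w_1,\dots,w_n$.

We first bound $R$ from below. We may generate the sample by drawing an independent sequence of conditional copies for every $y\in Q$, and then using the sequence with $y=Y_t$. Since $n\le r^D/D!$, the first $l-1$ points of the sequence of index $y$ lie on an admissible hypersurface $F_y=0$ of degree at most $r$. The pair $(Y_t,Z^l)$ is independent of these polynomials and has the law of $(Y_t,Z_t)$. If $w_l$ is in the span of $w_1,\dots,w_{l-1}$, then $F_{Y_t}(Z^l)=0$. Thus \eqref{esc} gives
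\begin{equation}\label{rank}
\bbE R\ge(1-\kappa)n .
\end{equation}

For $p\nmid b$, let $n_p$ be the number of distinct residues among the $Z^l \bmod p$. Take a non-zero $R\times R$ minor of the matrix with rows $w_l$. It is an integer of absolute value at most $n!\,e^{Ctrn}$. Subtracting congruent rows from one another shows that it is divisible by $p^{(R-n_p)_+}$. Hence
$$\sum_{p\nmid b}(R-n_p)_+\le Ctrn .$$
We take expectations and use \eqref{rank}. Apart from at most $Ctr/\kappa\le B^{1-\kappa/2}$ exceptions, all primes satisfy $p\nmid b$ and
\begin{equation}\label{many}
\bbE\, n_p\ge(1-2\kappa)n .
\end{equation}

Fix such a prime. Let $\xi$ be the conditional probability, given $Y_t$, of the residue actually taken by $Z_t \bmod p$. A residue of conditional probability $x$ appears in the sample with probability at most $\min(1,nx)$. Summing over residues gives
$$\bbE\,n_p\le n\,\bbE\min\left(1,\frac1{n\xi}\right).$$
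With \eqref{many} we obtain $\bbP(\xi>2/n)\le4\kappa$. Therefore, for large $B$,
$$H(Z_t \bmod p\ |\ Y_t)=\bbE\log(1/\xi)\ge(1-4\kappa)\log(n/2)\ge(1-6\kappa)D\log B .$$
Decreasing $\eta$ so that $\eta\le\kappa/2$ completes the proof.
\end{proof}

\section{Proof of Theorem \ref{main}}

Fix $\gep\in(0,1/2)$. We show that
\begin{equation}\label{goal}
(1-2\gep)\tau\log q\le\tm(1-\gep)\le\tm(\gep)\le(1+\gep)\tau\log q
\end{equation}
and $|\log|\Gamma_q|-D\log q|\le2\gep\log q$ for almost all $q$, and for almost all primes $q$. The theorem then follows by a diagonal argument.

We fix a large integer $M$, then a small $\kappa>0$ depending on $\gep$ and $M$, and we consider $q\le x$ with $x\to\infty$.

\subsection{The entropy at time $\tau\log x$}

Let $m=m(q)$ be the largest divisor of $q$ all of whose prime factors exceed $x^\kappa$. We keep only those $q$ for which
\begin{itemize}
\item[(a)] the product of the prime powers $p^a\,\|\,q$ with $a\ge2$ is at most $M$;
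\item[(b)] $m\ge x^{1-\sqrt\kappa}$.
\end{itemize}
The sum of the reciprocals of the powerful numbers converges, so (a) excludes a proportion of integers which tends to $0$ as $M\to\infty$. For large $x$,
$$\sum_{q\le x}\log (q/m)\le x\sum_{p\le x^\kappa}\frac{\log p}{p-1}\le2\kappa x\log x .$$
So (b) excludes at most $(4\sqrt\kappa+o(1))x$ integers. Among the primes, these conditions exclude only those below $x^{1-\sqrt\kappa}$.

For large $x$, condition (a) gives $m=p_1\cdots p_n$ with $x^\kappa<p_1<\dots<p_n$ and $n\le N:=\lceil1/\kappa\rceil$. Set $m_l:=p_1\cdots p_l$, and let $G_l$ be the reduction of $\Ad\Gamma$ modulo $m_l$. The entries of $\Ad g$ are fixed rational polynomials in the entries of $g$ and in $\det g^{-1}$, so $G_l$ is a quotient of $\Gamma_q$. A fixed variety of dimension $D$ has at most $Cp^D$ points modulo $p$, and therefore
\begin{equation}\label{size}
|G_l|\le C^Nm_l^D,\qquad|\Gamma_q|\le x^{D+o(1)} .
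\end{equation}

Choose $\gep_N,\gep_{N-1},\dots,\gep_1>0$ in this order, so that $\gep_1+\dots+\gep_N\le\kappa$ and
$$\gep_1+\dots+\gep_{l-1}\le\kappa\,\eta(\gep_l)/2\qquad\text{for all }l\le N .$$
Let $B_l$ be the power of two with $B_l/2<p_l\le B_l$. Set $t_0:=0$ and $t_l:=t_{l-1}+\lceil(\tau+\gep_l)\log B_l\rceil$. We prove by induction on $l$ that, for all $q$ outside a negligible set,
\begin{equation}\label{induc}
H(Z_{t_l}\bmod m_l)\ge D\log m_l-(\gep_1+\dots+\gep_l)\log x .
\end{equation}

The case $l=0$ is trivial. If \eqref{induc} holds for $l-1$, then by \eqref{size} we may apply Proposition \ref{sieve} with $Q=G_{l-1}$, $s=t_{l-1}$, $B=B_l$ and $\gep=\gep_l$. The entropy of a walk on a group is non-decreasing in time. So the chain rule gives \eqref{induc} for $l$, unless $p_l$ is one of the exceptional primes attached to $m_{l-1}$ and $B_l$.

Let $\eta:=\min_l\eta(\gep_l)$. The number of $q\le x$ for which an exceptional prime occurs at some stage is at most
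$$\sum_{m'\le x}\ \sum_{B=2^i\ge x^\kappa}B^{1-\eta}\,\frac{2x}{m'B}=O\left(x^{1-\kappa\eta}\log x\right).$$
This is negligible, even compared with the number of primes up to $x$.

For the remaining $q$ we have $t_n\le(\tau+2\kappa)\log x$. By (b) and \eqref{induc},
\begin{equation}\label{entropy}
H(X_{t_n}\bmod q)\ge H(Z_{t_n}\bmod m)\ge\left(D-(D+1)\sqrt\kappa\right)\log x .
\end{equation}
In particular both $|\Gamma_q|$ and $|G_n|$ are at least $x^{D-(D+1)\sqrt\kappa}$. With \eqref{size}, this gives the estimate on $\log|\Gamma_q|$.

\subsection{The upper bound}

Let $f$ be the density of $X_{t_n}\bmod q$ with respect to $\pi_q$, and write $f_*:=f(X_{t_n}\bmod q)$. By \eqref{size} and \eqref{entropy}, we have $\bbE\log f_*\le2D\sqrt\kappa\log x$ for large $x$. Also $\bbE(\log f_*)_-\le1$. Setting $A:=\kappa^{1/4}\log x$, we get
$$\bbP(\log f_*>A)\le3D\kappa^{1/4}.$$

The function $f\mathbf 1_{\{\log f\le A\}}$ has norm at most $e^{A/2}$ in $L^2(\pi_q)$. By (a), the bound (K3) applies with a constant $\gamma$ depending only on $M$ and $\mu$. Hence
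$$d_q(t_n+u)\le3D\kappa^{1/4}+(1-\gamma)^ue^{A/2}.$$
For $u=\lceil A/\gamma\rceil$ the last term tends to zero. Since $\log q\ge(1-\sqrt\kappa)\log x$, the upper bound in \eqref{goal} holds when $\kappa$ is small enough.

\subsection{The lower bound}

Let $I$ attain the maximum in the definition of $\tau$. The Galois group of $\overline\bbQ$ permutes the ideals $\fg_i$. As $\Gamma$ consists of rational matrices, it acts with the same kernel on conjugate ideals. Adding conjugates to $I$ thus leaves $h_I$ unchanged, and by maximality $I$ is Galois-invariant. So $\bigoplus_{i\in I}\fg_i$ and its complementary ideal are defined over $\bbQ$. In an adapted rational basis, $Z_t$ splits into two diagonal blocks. This change of basis is invertible modulo $m$ when $x$ is large.

Take $t:=\lfloor(1-\gep)\tau\log x\rfloor$. By (K1), with probability tending to one the first block belongs to a fixed set of size at most
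$$e^{(1+\gep/2)h_It}\le x^{3|I|(1-\gep/2)} .$$
The second block takes at most $C^Nx^{D-3|I|}$ values modulo $m$. Hence $Z_t\bmod m$ concentrates on at most $C^Nx^{D-3\gep/2}$ elements of $G_n$. If $(D+1)\sqrt\kappa<\gep$, this is a vanishing fraction of $G_n$. Since $G_n$ is a quotient of $\Gamma_q$, we get $d_q(t)\to1$, which is the lower bound in \eqref{goal}.

\medskip

Letting first $\kappa\to0$ and then $M\to\infty$ shows that the integers for which \eqref{goal} or the estimate on $|\Gamma_q|$ fails have density zero. For primes the exceptional set is already negligible for fixed small $\kappa$. \qed

\begin{remark}
For each $\gep$, the proof shows that \eqref{goal} fails for only $O(x^{1-c})$ primes $q\le x$, with $c=c(\gep,\mu)>0$. It does not identify these primes. The restriction to factors of rank one is used essentially only in Lemma \ref{expand}. In higher rank a coset need not determine the increment, and we do not know whether \eqref{expa} still holds with the sharp constant.
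\end{remark}

\end{document}
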